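\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,parskip,enumitem}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Left}{Left}
\DeclareMathOperator{\Up}{Up}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}

\title{Towers of flags and the inhomogeneous multispecies TASEP on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
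\tableofcontents

\begin{abstract}
We study the TASEP on a ring in which particles of types $a<b$ trade places at rate $x_a-y_b$. For three types this is the three-parameter model that Mandelshtam solved with toric tableaux. For any number of types and any multiplicities, we give a divided difference formula for the stationary weights, and we prove that they are Laurent polynomials in the rates with nonnegative integer coefficients. This settles Cantini's positivity conjecture. When all particles are distinct, we identify every weight as a flagged analogue of a $k$-Schur function, and we prove the Schubert positivity conjecture of Lam and Williams, together with a version for general $y$. Both positivity results come from writing the weights as Euler class integrals over towers of flags.
\end{abstract}

\section{Introduction}

The stationary weights of an exclusion process are often polynomials with nonnegative coefficients, although nothing in the balance equations predicts it. For the totally asymmetric simple exclusion process (TASEP) on a ring, the usual explanation is a combinatorial model, such as the multiline queues of Ferrari and Martin \cite{FM07} or the toric rhombic alternative tableaux of Mandelshtam \cite{Man17}. Here we give a geometric explanation, which applies to a larger family of rates and detects a stronger kind of positivity.

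In the multispecies TASEP, each site of a ring holds a particle of one of the types $1,\dots,n$, and a particle may overtake its right neighbor if that neighbor has a larger type. We consider the inhomogeneous model of Cantini \cite{Can16}, where type $a$ overtakes type $b$ at rate $x_a-y_b$.

Two special cases motivate us. The first is $n=3$, where the three rates are arbitrary. Mandelshtam \cite{Man17} expressed each stationary weight of this model as a sum over tableaux of monomials in the rates. Her work has since been extended to particles hopping in both directions \cite{CMW20}, but with rates that depend only on the direction. The second case is $y=0$, with one particle of each type. Lam and Williams \cite{LW12} conjectured that the weights are then polynomials with nonnegative coefficients and, more strongly, nonnegative sums of Schubert polynomials. The weaker statement follows from a multiline queue formula proposed by Ayyer and Linusson \cite{AL14} and proved by Arita and Mallick \cite{AM13}.

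For general $x$ and $y$, Cantini \cite{Can16} found exchange equations that determine the weights, and conjectured that the weights have nonnegative coefficients as polynomials in $x$ and $-y$. He also showed that $n$ of the states factor into double Schubert polynomials. Kim and Williams \cite{KW23} extended the factorization to all evil-avoiding permutations. These are exponentially many of the $n!$ states, and as far as we know, this is the furthest that either conjecture has been taken. We prove both conjectures for all states. We also extend the positivity in the rates shown in \cite{Man17} from three types to any number of types, with any multiplicities. Our proofs do not list the terms of the positive expansions; we return to this in Section \ref{sec_concl}.

Section \ref{sec_model} defines the model, states the results, and derives two explicit formulas for the weights. Section \ref{sec_rates} uses the first formula to prove positivity in the rates. Section \ref{sec_schubert} uses the second to prove Schubert positivity.

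\section{The multispecies TASEP and its stationary weights}\label{sec_model}

Fix positive integers $m_1,\dots,m_n$ with sum $N$. A state is a word $W=W_1\cdots W_N$, read cyclically, in which the letter $a$ occurs $m_a$ times. Two cyclically adjacent letters undergo the transition
\[
ab\longrightarrow ba\qquad\text{at rate } r_{ab}=x_a-y_b,\qquad\text{for } a<b.
\]
When all rates are positive, the chain is irreducible. We define the \emph{weight} of a state by
\[
\psi(W)=\frac{\Pr(W)}{\Pr(1^{m_1}2^{m_2}\cdots n^{m_n})},
\]
where $\Pr$ is the stationary distribution. It is a rational function of $x$ and $y$.

For $n=3$, renaming the types $1,2,3$ as $2,1,0$ gives the model of \cite{Man17}, with $t=r_{13}$, $d=r_{12}$ and $e=r_{23}$. Its solution reads as follows in our normalization.

\begin{thm}[\cite{Man17}]\label{thm_man}
For $n=3$, we have $\psi(W)=\sum_R (d/t)^{\Left(R)}(e/t)^{\Up(R)}$. The sum is over the toric rhombic alternative tableaux $R$ of type $W$, and $\Left$ and $\Up$ count the left-arrows and up-arrows in 20-tiles.
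\end{thm}

We show that a sum of this shape exists for every $n$.

\begin{thm}\label{thm_rates}
For all $n$ and $m_1,\dots,m_n$, the weight $\psi(W)$ of every state can be written as a Laurent polynomial in the rates $r_{ab}$, $a<b$, with nonnegative integer coefficients.
\end{thm}

More can be said when every $m_a=1$, so that the states are permutations $w\in S_n$. We then use the normalization of \cite{LW12,Can16,KW23},
\[
\Psi_w=\psi(w)\prod_{a<b}r_{ab}^{\,b-a-1}.
\]

\begin{defn}
A letter $c$ lies \emph{between $b$ and $b+1$} if, reading $w$ cyclically to the right from $b$, we meet $c$ before $b+1$. Set
\[
\eta_w=\prod_{(b,c)}r_{1c}r_{2c}\cdots r_{bc},
\]
where $(b,c)$ runs over the pairs with $c\geq b+2$ such that $c$ does not lie between $b$ and $b+1$.
\end{defn}

This is the factor called $\operatorname{xyFact}(w)$ in \cite{KW23}, where the $y$'s are indexed in reverse. Let $\tau_1,\tau_2,\dots$ be new variables. We write $\Sch_\sigma(x;\tau)$ for the double Schubert polynomials, normalized so that $\Sch_{21}=x_1-\tau_1$.

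\begin{thm}\label{thm_perm}
Let $w\in S_n$, and let $P$ be either $\Psi_w$ or $\Psi_w/\eta_w$.
\begin{enumerate}
\item[i.] $P$ can be written as a polynomial in the rates with nonnegative integer coefficients.
\item[ii.] In the expansion $P=\sum_\sigma c_\sigma\,\Sch_\sigma(x;\tau)$, each $c_\sigma$ can be written as a polynomial in the differences $\tau_i-y_b$ with nonnegative integer coefficients.
\end{enumerate}
\end{thm}

Expanding the rates in (i), and setting $\tau=y=0$ in (ii), gives the two conjectures.

\begin{cor}\label{cor_conj}
Let $w\in S_n$.
\begin{enumerate}
\item[i.] (Conjectured in \cite{Can16}.) $\Psi_w$ is a polynomial in the $x_a$ and the $-y_b$ with nonnegative integer coefficients.
\item[ii.] (Conjecture 1(3) of \cite{LW12}.) At $y=0$, $\Psi_w$ is a nonnegative integral sum of Schubert polynomials in $x$. This remains true after the monomial $\eta_w$ is divided out.
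\end{enumerate}
\end{cor}

\subsection{A solution by divided differences}

We extend the weight of $W$ to a linear functional on polynomials, which we build one type at a time. In this subsection, $W$ is an arbitrary word and $N$ is its length.

Let $\KK=\mathbb{Q}(x,y)$. The transposition $s_k$ acts on words and on $\KK[u_1,\dots,u_N]$, and $\partial_kf=(f-s_kf)/(u_k-u_{k+1})$. Write $\rot W=W_2\cdots W_NW_1$. A \emph{twist} is a polynomial $\gamma\in\KK[u]$ that does not vanish at any $x_a$. Given a twist, we put $\gamma(A)=\prod_i\gamma(x_{A_i})$ for a word $A$, and
\[
\Omega f=\gamma(u_1)\,f(u_2,\dots,u_N,u_1).
\]

\begin{defn}\label{def_D}
Suppose that $W$ ends in its largest letter $b$, which occurs $m$ times. Write
\[
W=A_1b\,A_2b\cdots A_mb,\qquad W'=A_1A_2\cdots A_m,
\]
and attach variables $v_1,\dots,v_M$ to the letters of $W'$, where $M=N-m$. The positions of $A_cb$ in $W$ form the $c$'th \emph{block}. Let $T_kf=\partial_k\big((u_k-y_b)f\big)$.

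To obtain $D_Wf\in\KK[v_1,\dots,v_M]$ from $f\in\KK[u_1,\dots,u_N]$, do the following for each block $[i,j]$. Apply $T_iT_{i+1}\cdots T_{j-1}$, with the rightmost operator acting first. Then set $u_i=x_b$, and replace $u_{i+1},\dots,u_j$, in order, by the variables of the corresponding word $A_c$. Finally, let
\[
\Pi_W=\prod_{c=1}^m\ \prod_{v_k\text{ attached to }A_c}(v_k-y_b)^{m-c},
\]
and let $\overline\Pi_W$ be the value of $\Pi_W$ at $v_k=x_{W'_k}$.
\end{defn}

\begin{defn}\label{def_L}
We define $L_W=L^\gamma_W:\KK[u_1,\dots,u_N]\to\KK$ by recursion on the number of distinct letters. For the empty word it is the identity. If $W$ ends in its largest letter $b$, then
\begin{equation}\label{eq_create}
L_W^\gamma(f)=L_{W'}^{\gamma'}(\Pi_WD_Wf)\big/\,\overline\Pi_W,\qquad\text{where }\gamma'=\gamma\cdot(u-y_b)^m.
\end{equation}
Otherwise write $W=BA$, where $B$ ends in the largest letter and $A$ does not contain it, and set
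\begin{equation}\label{eq_rotate}
L_{BA}(f)=L_{AB}(\Omega^{|A|}f)\big/\gamma(A).
\end{equation}
\end{defn}

The next relations take the place of a Matrix Ansatz. They are modelled on the exchange equations of \cite{Can16}, and the removal of one type at a time follows the pattern of the nested Bethe Ansatz.

\begin{prop}\label{prop_rel}
For every word $W$ and every twist, the following hold.
\begin{enumerate}
\item[(S)] If $g$ is symmetric in $u_1,\dots,u_N$, then $L_W(gf)=g(x_{W_1},\dots,x_{W_N})L_W(f)$.
\item[(C)] $L_{\rot W}(f)=L_W(\Omega f)/\gamma(x_{W_1})$. Thus \eqref{eq_rotate} holds for all words $A$ and $B$.
\item[(R)] Let $1\leq k<N$, $a=W_k$ and $a'=W_{k+1}$. If $s_kg=g$, then
\[
L_W\big((u_{k+1}-x_a)g\big)=\begin{cases}-r_{aa'}L_W(g)&\text{if }a<a',\\ 0&\text{if }a=a',\\ r_{a'a}L_{s_kW}(g)&\text{if }a>a'.\end{cases}
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the number of distinct letters, and let $b$ be the largest. The operators $T_k$ and $\Omega$ commute with multiplication by a symmetric $g$, and the substitution in $D_W$ turns $g$ into a symmetric polynomial in the $v_k$. This gives (S).

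Property (C) is immediate from \eqref{eq_rotate} unless the letter being moved is $b$. For that case, we must show that $W=A_1b\cdots A_mb$ and $W^+=A_2b\cdots A_mbA_1b$ satisfy
\begin{equation}\label{eq_block}
L_{W^+}(f)=L_W(\Omega^{\alpha+1}f)/\gamma(A_1b),\qquad\text{where }\alpha=|A_1|.
\end{equation}
Write $h^\circ=h(v_{\alpha+1},\dots,v_M,v_1,\dots,v_\alpha)$. The factor $\gamma(u_1)\cdots\gamma(u_{\alpha+1})$ in $\Omega^{\alpha+1}f$ is symmetric in the first block, so
\[
D_W\Omega^{\alpha+1}f=\gamma(x_b)\,(D_{W^+}f)^\circ\prod_{k\leq\alpha}\gamma(v_k).
\]
Comparing exponents, we also have
\[
\Pi_{W^+}^\circ\prod_{k\leq\alpha}(v_k-y_b)^m=\Pi_W\prod_{k\leq M}(v_k-y_b),
\]
and the same identity holds after evaluation at $v_k=x_{W'_k}$. Now expand $L_{W^+}(f)$ by \eqref{eq_create}, and use (C) with the twist $\gamma'$ to pass from $A_2\cdots A_mA_1$ to $W'$. By the two displays, the result differs from the right side of \eqref{eq_block} only by the factor $\prod_k(v_k-y_b)/(x_{W'_k}-y_b)$ inside $L_{W'}$. This factor acts as $1$ by (S).

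We turn to (R). By (C), the relation for $(W,k)$ implies the relation for $(\rot W,k-1)$ if $k\geq2$, and for $(\rot^2W,N-1)$ if $k=1$. So for each pair of adjacent particles, it is enough to check one rotation that keeps them adjacent.

\emph{Case 1: both letters are smaller than $b$.} Rotate so that $W$ ends in $b$. Then $k$ and $k+1$ lie in a block $[i,j]$ with $k+1<j$. Apply to $g$ the operator $T_{k+2}\cdots T_{j-1}$ and the operators $T$ of all other blocks, and call the result $h$. These operators do not involve $u_k$ or $u_{k+1}$, so $\tilde h=(u_k-y_b)(u_{k+1}-y_b)h$ is fixed by $s_k$. By the braid relation, $T_kT_{k+1}h=\partial_k\partial_{k+1}\tilde h$ is annihilated by $\partial_{k+1}$. Moreover,
\[
T_kT_{k+1}(u_{k+1}h)=\partial_k(\tilde h+u_{k+2}\partial_{k+1}\tilde h)=u_{k+2}\,T_kT_{k+1}h.
\]
The remaining operators $T_i,\dots,T_{k-1}$ do not involve $u_{k+1}$ or $u_{k+2}$. Thus, if the two letters occupy positions $k'$ and $k'+1$ of $W'$, then $D_Wg$ is fixed by $s_{k'}$ and $D_W(u_{k+1}g)=v_{k'+1}D_Wg$. The polynomial $\Pi_W$ is also fixed by $s_{k'}$, and $D$, $\Pi$, $\overline\Pi$ are the same for $W$ and $s_kW$. So (R) follows from (R) for $W'$.

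\emph{Case 2: the second letter is $b$.} Rotate so that $k=N-1$. If $a=b$, the last block is $\{N\}$, and $D_W$ sets $u_N=x_b$. If $a<b$, then $T_{N-1}((u_N-y_b)g)=0$, and $u_N-x_a=(u_N-y_b)-r_{ab}$. Either way (R) holds.

\emph{Case 3: the letters are $ba$ with $a<b$.} Rotate so that $W=A_1b\cdots A_mba$, and put
\[
\widehat W=aA_1b\cdots A_mb,\qquad W^*=s_{N-1}W=A_1b\cdots A_mab.
\]
By (C), we have $L_W((u_N-x_b)g)=L_{\widehat W}(f)/\gamma(x_a)$, where $f=\gamma(u_1)(u_1-x_b)g(u_2,\dots,u_N,u_1)$. Every polynomial $h$ satisfies
\[
T_1\big(\gamma(u_1)(u_1-x_b)h\big)\big|_{u_1=x_b}=(u_2-y_b)\gamma(u_2)\,h(u_2,x_b,u_3,\dots,u_N).
\]
The operators in $D_{\widehat W}$ other than $T_1$ act on the first $N-1$ arguments of $g$ exactly as the operators in $D_{W^*}$ other than $T_{N-1}$ do. Since $T_{N-1}g=g$, we obtain
\[
D_{\widehat W}f=(v_1-y_b)\gamma(v_1)\,(D_{W^*}g)(v_2,\dots,v_M,v_1).
\]
Also $\Pi_{\widehat W}=(v_1-y_b)^{m-1}\Pi_{W^*}(v_2,\dots,v_M,v_1)$ and $\overline\Pi_{\widehat W}=r_{ab}^{m-1}\overline\Pi_{W^*}$. The factors in $v_1$ combine to $\gamma'(v_1)$. Hence \eqref{eq_create} and (C) for $\widehat W'$ give
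\[
L_W\big((u_N-x_b)g\big)=\frac{\gamma'(x_a)}{\gamma(x_a)\,r_{ab}^{m-1}}\,L_{W^*}(g)=r_{ab}L_{W^*}(g).\qedhere
\]
\end{proof}

\begin{thm}\label{thm_solution}
For every state $W$, we have $\psi(W)=L_W(1)$, taken with the twist $\gamma=1$.
\end{thm}

\begin{proof}
Consider the weights $L_W(1)$, which are invariant under rotation by (C). Relation (R) with $g=1$ says that $L_W(u_{k+1}-x_{W_k})$ is the flow into $W$ minus the flow out of $W$ across the bond $(k,k+1)$. By (C), the same holds for the bond $(N,1)$ with $u_{N+1}=u_1$. The sum over all bonds is $L_W(\sum_ku_k-\sum_kx_{W_k})$, which is zero by (S). So these weights are stationary.

If $W$ is sorted, then $D_W1=1$, the polynomial $\Pi_W$ is symmetric, and $W'$ is sorted. By (S) and induction, $L_W(1)=1$ for every twist.
\end{proof}

We now unwind the recursion. Let $M_b=m_1+\dots+m_b$. For each $b$, delete the letters larger than $b$ from $W$, and choose a rotation $W^{(b)}$ of the result that ends in $b$. For $b<n$, choose $0\leq\kappa_b<M_b$ with $(W^{(b+1)})'=\rot^{\kappa_b}W^{(b)}$. Let $\Omega_b$ be the operator $\Omega$ in $M_b$ variables with the twist
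\[
\gamma_b=\prod_{c>b}(u-y_c)^{m_c},
\]
and let $\widetilde D_b=\Pi_{W^{(b)}}D_{W^{(b)}}$, with its output variables renamed $u_1,u_2,\dots$.

\begin{cor}\label{cor_operator}
We have $\psi(W)=\Phi_W/\mu_W$, where
\[
\Phi_W=\widetilde D_1\,\Omega_1^{\kappa_1}\,\widetilde D_2\,\Omega_2^{\kappa_2}\cdots\Omega_{n-1}^{\kappa_{n-1}}\,\widetilde D_n(1),\qquad
\mu_W=\prod_{b\leq n}\overline\Pi_{W^{(b)}}\prod_{b<n}\gamma_b\big(W^{(b)}_1\cdots W^{(b)}_{\kappa_b}\big).
\]
In particular, $\Phi_W$ is a polynomial in $x$ and $y$, and $\mu_W$ is a monomial in the rates.
\end{cor}

\begin{example}
Let $W=1213$. Then $W^{(2)}=112$ and $\kappa_2=1$, so $\mu_W=r_{13}$. We have $T_1T_2(u_1-y_3)=u_1+u_2-y_2-y_3$, which is evaluated at $(u_1,u_2)=(x_2,x_1)$. Thus $\psi(W)=(r_{12}+r_{23})/r_{13}=(d+e)/t$, in agreement with Theorem \ref{thm_man}.
\end{example}

\subsection{A raising operator formula for permutations}\label{sec_raising}

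Let $w\in S_n$. Now $\kappa_b$ is the number of letters $a<b$ that lie between $b$ and $b+1$. The exponent of $r_{ac}$ in $\mu_w$ is the number of $b$ with $a<b<c$ such that $a$ lies between $b$ and $b+1$. This is the number of full turns made by a walk to the right that visits $a,a+1,\dots,c$ in order. It therefore also counts the $b$ with $a\leq b\leq c-2$ such that $c$ lies between $b$ and $b+1$. Consequently,
\begin{equation}\label{eq_eta}
\Psi_w=\eta_w\Phi_w.
\end{equation}

\begin{defn}\label{def_pq}
Keep a list of consecutive variables, initially $(z_1)$. For $b=1,\dots,n-1$, perform $\kappa_b$ \emph{rotations} and then one \emph{extension}. A rotation discards the first variable of the list and appends the next unused one, while an extension only appends. Let $\ell=\kappa_1+\dots+\kappa_{n-1}$, so that the final list is $(z_{\ell+1},\dots,z_{\ell+n})$.

Let $p_j$ be the length of the list just after $z_j$ is appended, with $p_1=1$. For $j\leq\ell$, let $q_j$ be its length just before $z_j$ is discarded, and put $\lambda_j=n-q_j$.
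\end{defn}

The sequences $p_j$, $q_j$ and $j-p_j$ are weakly increasing, and $p_j\leq q_j$. For $i\leq\ell$ and $i<j$, the variables $z_i$ and $z_j$ are in the list together if and only if $j-p_j<i$, or equivalently $j<i+q_i$. The partition $\lambda$ has $\kappa_b$ parts equal to $n-b$.

Below, $\Res$ extracts the coefficient of $(z_1\cdots z_\ell)^{-1}$ after each $1/(z_j-x_a)$ is expanded in powers of $1/z_j$. We write $\Res_{z_j}$ for the same operation in one variable.

\begin{thm}\label{thm_raising}
For every $w\in S_n$,
\begin{equation}\label{eq_res}
\Phi_w=\Res\ \prod_{j=1}^{\ell}\frac{\prod_{c>p_j}(z_j-y_c)\ \prod_{j-p_j<i<j}(z_j-z_i)}{\prod_{a\leq q_j}(z_j-x_a)}.
\end{equation}
Equivalently, define $h^{(j)}_k$ by $\sum_kh_k^{(j)}\zeta^k=\prod_{c>p_j}(1-y_c\zeta)\big/\prod_{a\leq q_j}(1-x_a\zeta)$, and let $R_{ij}$ raise the $i$'th subscript and lower the $j$'th by one. Then
\begin{equation}\label{eq_raising}
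\Phi_w=\prod_{\substack{1\leq i<j\leq\ell\\ j<i+n-\lambda_i}}(1-R_{ij})\ h^{(1)}_{\lambda_1}\cdots h^{(\ell)}_{\lambda_\ell}.
\end{equation}
\end{thm}

\begin{proof}
For a permutation $V$ of $1,\dots,b$, treat the $z_j$ as scalars and set
\[
F_V(z_1,\dots,z_b)=L_V^{\gamma_b}(K_b),\qquad K_b=\prod_{1\leq j<k\leq b}(z_j-u_k).
\]
The coefficient of $z_1^{b-1}z_2^{b-2}\cdots z_{b-1}$ in $F_V$ is $L_V^{\gamma_b}(1)$. We compute the effect of each step on $F_V$.

First append the letter $b+1$ to $V$, and apply $T_b,T_{b-1},\dots,T_1$ in turn to $K_{b+1}$. When $T_k$ is applied, the polynomial is $z_k-u_{k+1}$ times a factor fixed by $s_k$, and $T_k(z_k-u_{k+1})=z_k-y_{b+1}$. After renaming the variables, we are left with $K_b\prod_{j\leq b}(z_j-y_{b+1})$. Hence
\begin{equation}\label{eq_Fext}
F_{V\,(b+1)}=F_V\prod_{j\leq b}(z_j-y_{b+1}).
\end{equation}
Next we claim that
\begin{equation}\label{eq_Frot}
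\gamma_b(x_{V_1})\,F_{\rot V}(z_2,\dots,z_{b+1})=\Res_{z_1}\frac{\gamma_b(z_1)\prod_{j=2}^b(z_j-z_1)}{\prod_{a\leq b}(z_1-x_a)}\,F_V(z_1,\dots,z_b).
\end{equation}
Apply (S) to the coefficients of the series $1/\prod_k(z_1-u_k)$. It shows that dividing $F_V$ by $\prod_{a\leq b}(z_1-x_a)$ replaces the factor $\prod_{k\geq2}(z_1-u_k)$ of $K_b$ by $1/(z_1-u_1)$. The residue then sets $z_1=u_1$, so the right side of \eqref{eq_Frot} is
\[
L_V^{\gamma_b}\Big(\gamma_b(u_1)\prod_{j=2}^b(z_j-u_1)\prod_{2\leq j<k\leq b}(z_j-u_k)\Big).
\]
By (C), this is the left side.

Start from $F_1=1$, and use \eqref{eq_Frot} for each rotation and \eqref{eq_Fext} for each extension in Definition \ref{def_pq}. A variable $z_j$ with $j\leq\ell$ receives $z_j-y_c$ from an extension when $p_j<c\leq q_j$, and from $\gamma_{q_j}$ when $c>q_j$. Thus $\mu_wF_{w^{(n)}}(z_{\ell+1},\dots,z_{\ell+n})$ is the right side of \eqref{eq_res} with the extra factors
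\[
\prod_{c>p_j}(z_j-y_c)\prod_{j-p_j<i\leq\ell}(z_j-z_i),\qquad \ell<j\leq\ell+n,
\]
inserted inside the residue. The $j$'th of these is monic in $z_j$ of degree $n-(j-\ell)$. Taking the coefficient of $z_{\ell+1}^{n-1}z_{\ell+2}^{n-2}\cdots z_{\ell+n-1}$ gives \eqref{eq_res}, since $\Phi_w=\mu_w\psi(w)$. Writing $z_j-z_i=z_j(1-z_i/z_j)$ turns \eqref{eq_res} into \eqref{eq_raising}.
\end{proof}

\begin{example}
For $w=1324$, we have $\kappa_2=\kappa_3=1$, $\lambda=(2,1)$, $(p_1,p_2)=(1,2)$ and $\eta_w=r_{14}$. So
\[
\Phi_w=h_2^{(1)}h_1^{(2)}-h_3^{(1)}=r_{12}r_{13}r_{23}+r_{12}r_{13}r_{34}+r_{12}r_{24}r_{34}+r_{13}r_{23}r_{24}+r_{23}r_{24}r_{34}.
\]
The permutation $w=13524$ is not evil-avoiding. Here $\lambda=(3,2,1,1)$, $\eta_w=r_{14}r_{15}r_{25}$, and
\[
\Phi_w=(1-R_{12})(1-R_{23})(1-R_{24})(1-R_{34})\,h_3^{(1)}h_2^{(2)}h_1^{(3)}h_1^{(4)}.
\]
\end{example}

\begin{remark}
If each $h_k^{(j)}$ is replaced by the complete symmetric function $h_k$, then \eqref{eq_raising} becomes the formula of Blasiak, Morse, Pun and Summers \cite{BMPS19} for the ungraded $(n-1)$-Schur function indexed by $\lambda$. In this sense, $\Phi_w$ is a flagged double $k$-Schur function. Likewise, Corollary \ref{cor_operator} resembles the rotation formula for Catalan functions in \cite{BMP24}. A link between the TASEP and core partitions already appears in the work of Lam \cite{Lam15}. We do not use these results.
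\end{remark}

\section{Positivity in the rates}\label{sec_rates}

Both of our formulas contain signs. We remove them by reading each formula as an integral in equivariant intersection theory, for which we refer to \cite{Ful98,EG98,AF24}. Throughout, $\TT$ is a complex torus, $\CC_\chi$ is its one-dimensional representation of weight $\chi$, and $e(\mathcal V)$ is the equivariant top Chern class of a bundle $\mathcal V$.

\subsection{A positivity lemma}

The following is a form of the familiar positivity of multidegrees (see \cite[Chapter 8]{MS05}).

\begin{lemma}\label{lem_pos}
Let $Y$ be an irreducible projective $\TT$-variety, $\mathcal V$ an equivariant vector bundle on $Y$, and $U$ a finite-dimensional representation with an equivariant bundle map $Y\times U\to\mathcal V$. Suppose that for every $k$, the locus where the cokernel has dimension at least $k$ has codimension at least $k$. Then $\int_Ye(\mathcal V)$ is a polynomial in the weights of $U$ with nonnegative integer coefficients.
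\end{lemma}

\begin{proof}
The map defines an invariant section of $\mathcal V$ over $Y\times U$. Let $Z$ be its zero scheme. Over a point where the cokernel has dimension $k$, the fiber of $Z$ has dimension $\dim U-\rk\mathcal V+k$. By the hypothesis, $Z$ has the expected dimension $\dim Y+\dim U-\rk\mathcal V$. A section with this property represents the top Chern class by a positive cycle supported on its zero scheme \cite[Proposition 14.1]{Ful98}, and the components of $Z$ are $\TT$-stable. Pushing forward to $U$, we find that $\int_Ye(\mathcal V)$ is a nonnegative integer combination of the equivariant classes $[X]_U$ of $\TT$-stable subvarieties $X\subseteq U$.

Each $[X]_U$ has the required form, by induction on $\dim U$. Choose an invariant hyperplane $H$, with $U/H$ of weight $\chi$. If $X\subseteq H$, then $[X]_U=\chi\,[X]_H$. Otherwise $[X]_U=[X\cap H]_H$, and the cycle $X\cap H$ is effective or zero.
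\end{proof}

\subsection{The tower of a state}

Let $\TT$ have the $x_a$ and $y_b$ as a basis of characters. Give each particle of type $a$ its own copy of $\CC_{-x_a}$, and let $V_b$ be the sum of the lines of all particles of type at most $b$. Put
\[
\mathbf V_b=V_b\oplus V_b\oplus\cdots,\qquad \theta(v_0,v_1,v_2,\dots)=(v_1,v_2,\dots).
\]
We identify $V_b$ with the first summand, which is the kernel of the surjection $\theta$. All our subbundles of $\mathbf V_b$ will lie in finitely many summands. For such a bundle $Q$, write
\[
\varepsilon_c(Q)=e(Q^*\otimes\CC_{-y_c}),\qquad\Gamma_b(Q)=\prod_{c>b}\varepsilon_c(Q)^{m_c}.
\]

\begin{defn}
A \emph{$b$-window} on $Y$ is a flag $Q_0\subset Q_1\subset\dots\subset Q_{M_b}$ of equivariant subbundles of $Y\times\mathbf V_b$, whose successive quotients are line bundles, such that $Q_{M_b}=\theta^{-1}Q_0$. Its \emph{roots} are the classes $u_j=c_1((Q_j/Q_{j-1})^*)$.
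\end{defn}

Windows are the periodic flags of the lattice model of the affine flag variety. We describe one operation on them for each kind of operator in Corollary \ref{cor_operator}.

\textbf{Rotation.} Given a $b$-window, the flag $Q_1\subset\dots\subset Q_{M_b}\subset\theta^{-1}Q_1$ is another one. Since $\theta$ identifies $\theta^{-1}Q_1/\theta^{-1}Q_0$ with $Q_1/Q_0$, its roots are $u_2,\dots,u_{M_b},u_1$. Also $\Gamma_b(Q_1)=\Gamma_b(Q_0)\gamma_b(u_1)$. Thus
\begin{equation}\label{eq_georot}
\Gamma_b(Q_1)\,f(u_2,\dots,u_{M_b},u_1)=\Gamma_b(Q_0)\,(\Omega_bf)(u_1,\dots,u_{M_b}).
\end{equation}

\textbf{Insertion.} Suppose we have a $(b-1)$-window on $Y$, with roots $v_k$. Write $W^{(b)}=A_1b\cdots A_mb$ and $a_c=|A_1|+\dots+|A_c|$, and let $\Lambda_1,\dots,\Lambda_m\subset V_b$ be the lines of the particles of type $b$. For each $c$, with $\alpha=|A_c|$, consider the flags
\[
Q_{a_{c-1}}=H_0\subset H_1\subset\dots\subset H_\alpha,\qquad H_i\text{ a hyperplane in }Q_{a_{c-1}+i}\oplus\Lambda_c.
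\]
They form a Bott--Samelson tower over $Y$, since $H_i/H_{i-1}$ is any line in the rank two bundle $(Q_{a_{c-1}+i}\oplus\Lambda_c)/H_{i-1}$. Let $\pi:Y'\to Y$ be the fiber product of these $m$ towers, and let $K_{b,c}$ be the bundle $H_\alpha$ of the $c$'th.

List the bundles $H_i\oplus\Lambda_1\oplus\dots\oplus\Lambda_{c-1}$ for $0\leq i\leq|A_c|$, taking $c=1,\dots,m$ in turn, and finish with $Q_{M_{b-1}}\oplus\Lambda_1\oplus\dots\oplus\Lambda_m$. The last bundle is the preimage of $Q_0$ under $\theta$ in $\mathbf V_b$. So this list is a $b$-window on $Y'$, and it again begins with $Q_0$.

\begin{lemma}\label{lem_insert}
If $u_1,\dots,u_{M_b}$ are the roots of the new window, then for every polynomial $f$,
\[
\pi_*\Big(\Gamma_b(Q_0)\,f(u)\prod_c\varepsilon_b(K_{b,c})\Big)=\Gamma_{b-1}(Q_0)\,(\widetilde D_bf)(v).
\]
\end{lemma}

\begin{proof}
Consider the $\mathbb P^1$-bundle of lines in a rank two bundle whose dual has Chern roots $\xi,\xi'$. If $u$ and $u'$ are the roots of the line and of its quotient, then $g(u,u')$ pushes forward to $(g(\xi,\xi')-g(\xi',\xi))/(\xi-\xi')$.

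Number the roots of the $c$'th block as $u_1,\dots,u_{\alpha+1}$. The rank two bundle used to choose $H_i$ is an extension of $Q_{a_{c-1}+i}/Q_{a_{c-1}+i-1}$ by the quotient line of the previous step, which for $i=1$ is $\Lambda_c$. So the pushforward along the $c$'th tower is $\partial_1\cdots\partial_\alpha$, followed by evaluation at $(x_b,v_{a_{c-1}+1},\dots,v_{a_c})$. Furthermore,
\[
\varepsilon_b(K_{b,c})=\varepsilon_b(Q_0)\prod_{k\leq a_{c-1}}(v_k-y_b)\prod_{i\leq\alpha}(u_i-y_b).
\]
The last product turns $\partial_1\cdots\partial_\alpha$ into $T_1\cdots T_\alpha$. Over all $c$, the middle products multiply to $\Pi_{W^{(b)}}$. Finally, $\Gamma_b(Q_0)\varepsilon_b(Q_0)^m=\Gamma_{b-1}(Q_0)$.
\end{proof}

Begin with a point, carrying the $0$-window $Q_0=0$. For $b=1,\dots,n$, perform an insertion and then, if $b<n$, perform $\kappa_b$ rotations. We call the resulting smooth projective variety $Y_W$ the \emph{tower} of $W$. Since $\Gamma_n=1$, and $\Gamma_0(0)=1$, pushing forward one stage at a time with \eqref{eq_georot} and Lemma \ref{lem_insert} gives
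\begin{equation}\label{eq_tower}
\Phi_W=\int_{Y_W}e(\mathcal V),\qquad\mathcal V=\bigoplus_{b,c}K_{b,c}^*\otimes\CC_{-y_b}.
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm_rates} and \ref{thm_perm}(i)]
Let $\Lambda_{b,c}$ be the line of the $c$'th particle of type $b$. We have $K_{b,c}\subseteq\mathbf V'_{b-1}\oplus\Lambda_{b,c}$, where $\mathbf V'_{b-1}$ consists of finitely many summands of $\mathbf V_{b-1}$. Put
\[
U=\bigoplus_{b,c}(\mathbf V'_{b-1})^*\otimes\CC_{-y_b}.
\]
Every weight of $U$ is a rate $x_a-y_b$ with $a<b$. Extending a linear form by zero on $\Lambda_{b,c}$ and restricting it to $K_{b,c}$ gives a map $Y_W\times U\to\mathcal V$. At each point, the dimension of its cokernel is the number of pairs $(b,c)$ with $\Lambda_{b,c}\subseteq K_{b,c}$.

The variety $Y_W$ is built in stages indexed by the pairs $(b,c)$, and each stage is a fiber bundle with irreducible fibers. On every fiber of stage $(b,c)$, the condition $\Lambda_{b,c}\subseteq K_{b,c}$ is closed, and it fails at the flag $H_i=Q_{a_{c-1}+i}$. Hence any $k$ of these conditions define a locus of codimension at least $k$.

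By Lemma \ref{lem_pos} and \eqref{eq_tower}, $\Phi_W$ is a polynomial in the rates with nonnegative integer coefficients. Theorem \ref{thm_rates} now follows from Corollary \ref{cor_operator}, and Theorem \ref{thm_perm}(i) from \eqref{eq_eta}.
\end{proof}

\section{Schubert positivity}\label{sec_schubert}

The tower $Y_W$ uses a splitting of $V_n$ into lines. To obtain Schubert positivity, we need a tower that depends only on a flag, so that it can be built over a Schubert variety. Formula \eqref{eq_res} provides one. The construction is a variant of the resolution of Kempf and Laksov \cite{KL74}, modified by a nilpotent operator.

Fix $w\in S_n$ and an integer $R\geq n$. Let $\TT$ have the $\tau_i$ and $y_b$ as a basis of characters, and let it act on $\CC^R$ with weights $-\tau_1,\dots,-\tau_R$. On the variety of complete flags in $\CC^R$, let $E_1\subset E_2\subset\cdots$ be the tautological bundles, and set $x_a=c_1((E_a/E_{a-1})^*)$. For $\sigma\in S_R$, let $X_\sigma$ be the Schubert variety whose dimension is the length of $\sigma$. We use the standard duality (see \cite{AF24})
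\begin{equation}\label{eq_dual}
\int_{X_\sigma}\Sch_{\sigma'}(x;\tau)=\delta_{\sigma\sigma'}\qquad\text{for }\sigma,\sigma'\in S_R.
\end{equation}

Take $\ell$, $p_j$ and $q_j$ from Definition \ref{def_pq}. Let $\mathbf E_a=E_a^{\oplus\ell}$, with the operator $\theta(v_1,\dots,v_\ell)=(v_2,\dots,v_\ell,0)$.

\begin{defn}
Let $\pi:Y_{w,\sigma}\to X_\sigma$ be the space of flags $0=Q_0\subset Q_1\subset\dots\subset Q_\ell$, with $\dim Q_j=j$, such that
\[
Q_j\subseteq P_j:=\{v\in\mathbf E_{q_j}\ :\ \theta v\in Q_{j-p_j}\}\qquad\text{for }1\leq j\leq\ell.
\]
Let $z_j=c_1((Q_j/Q_{j-1})^*)$.
\end{defn}

\begin{lemma}\label{lem_tower2}
The map $\pi$ is a tower of projective bundles, and for every polynomial $g$,
\[
\pi_*\,g(z_1,\dots,z_\ell)=\Res\ g(z_1,\dots,z_\ell)\prod_{j=1}^\ell\frac{\prod_{j-p_j<i<j}(z_j-z_i)}{\prod_{a\leq q_j}(z_j-x_a)}.
\]
\end{lemma}

\begin{proof}
Suppose that $Q_1,\dots,Q_{j-1}$ have been chosen. Since $\theta Q_i\subseteq Q_{i-1}$, we have $\theta^iQ_i=0$. As $j-p_j<\ell$ and the $q_i$ are weakly increasing,
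\[
Q_{j-p_j}\subseteq\mathbf E_{q_j}\cap\ker\theta^{\ell-1}=\theta\,\mathbf E_{q_j}.
\]
So $P_j$ is a vector bundle, and $\theta$ gives an exact sequence $0\to E_{q_j}\to P_j\to Q_{j-p_j}\to0$. Because $q_j$ and $j-p_j$ are weakly increasing, $P_j$ contains $Q_{j-1}$. Choosing $Q_j$ therefore means choosing a line in $P_j/Q_{j-1}$, a bundle of rank $q_j-p_j+1\geq1$.

If $\xi_1,\xi_2,\dots$ are the Chern roots of the dual of this bundle, then the pushforward from its projectivization is $g\mapsto\Res_{z_j}g/\prod_k(z_j-\xi_k)$. By the exact sequence,
\[
\prod_k(z_j-\xi_k)=\prod_{a\leq q_j}(z_j-x_a)\Big/\prod_{j-p_j<i<j}(z_j-z_i).
\]
Applying this for $j=\ell,\ell-1,\dots,1$ proves the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_perm}(ii)]
First let $P=\Psi_w/\eta_w=\Phi_w$. Take $R$ so large that the expansion of $P$ involves only $\sigma\in S_R$ and $\tau_1,\dots,\tau_R$. By \eqref{eq_dual}, $c_\sigma=\int_{X_\sigma}P$.

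Let $J_c$ be the number of $j\leq\ell$ with $p_j<c$. Since the $p_j$ are weakly increasing, these indices are $1,\dots,J_c$. Hence the bundle $\mathcal V=\bigoplus_cQ_{J_c}^*\otimes\CC_{-y_c}$ on $Y_{w,\sigma}$ has
\[
e(\mathcal V)=\prod_{j=1}^\ell\prod_{c>p_j}(z_j-y_c).
\]
Lemma \ref{lem_tower2} and \eqref{eq_res} show that $\pi_*e(\mathcal V)=\Phi_w$, and so $c_\sigma=\int_{Y_{w,\sigma}}e(\mathcal V)$. The variety $Y_{w,\sigma}$ is irreducible and projective. Each $Q_{J_c}$ is a subbundle of the trivial bundle $(\CC^R)^{\oplus\ell}$, so $\mathcal V$ is a quotient of a trivial bundle whose weights have the form $\tau_i-y_c$. Lemma \ref{lem_pos} applies, with zero cokernel.

For $P=\Psi_w$, note that each factor $r_{1c}\cdots r_{bc}$ of $\eta_w$ equals $e(E_b^*\otimes\CC_{-y_c})$. This bundle is a quotient of $(\CC^R)^*\otimes\CC_{-y_c}$. We add these bundles to $\mathcal V$ and argue as before.
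\end{proof}

\begin{remark}
Positivity in the differences $\tau_i-y_b$ is the notion used in triple Schubert calculus, where it was conjectured for products by Samuel \cite{Sam24} and proved by Gao and Xiong \cite{GX25}. It is the sense in which we answer Problem 11.3 of \cite{KW23}, on double Schubert expansions of the weights, for general $y$. We make no claim about the signs of the coefficients when the $\tau$'s are specialized to the $y$'s.
\end{remark}

\section{Concluding remarks}\label{sec_concl}

The geometric method needs no restriction on the number of types, and it reaches Schubert positivity, which multiline queues have not revealed. It also supplies the kind of geometric interpretation of the weights that Kim and Williams asked for in \cite[Section 11]{KW23}.

In one respect we fall short of Theorem \ref{thm_man}. Our explicit formulas involve signs, and our positive expansions come from an existence argument. We have not found tableaux that index their terms when $n\geq4$, so the problem of giving a cancellation-free combinatorial rule for general $y$ (see \cite[Problem 11.1]{KW23}) remains open. Theorem \ref{thm_rates} does show what to look for. Setting every rate equal to $1$, we see that any expansion of $\psi(W)$ of that kind has as many terms, counted with multiplicity, as the weight of $W$ in the homogeneous TASEP. These weights are counted by the multiline queues of \cite{FM07}. Thus there is a way to assign a Laurent monomial in the rates to each multiline queue so that their sum is $\psi(W)$, and it would be very interesting to describe one directly.

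\end{document}
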